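\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ls}{\lesssim}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rRe}{\operatorname{Re}}
\newcommand{\ion}{\mathrm{ion}}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
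\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Local Decay and Scattering above the Ionization Threshold in the
Standard Model of Non-relativistic Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long-time dynamics of the standard model of non-relativistic QED,
without infrared cut-off, at energies which allow ionization. For any number of
electrons and any coupling constant, every state with energy less than $mc^2/2$
above the bottom of the spectrum is the sum of a Rayleigh scattering state and
a state in which the particle system breaks up. For one weakly coupled electron
we construct the asymptotic velocity, prove Einstein's photoelectric equation
and the Bloch-Nordsieck law, and show that the hydrogen atom has no singular
continuous spectrum.
\end{abstract}

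\section{Introduction}

An atom or molecule with static nuclei and $n$ spinless electrons, coupled to
the quantized electromagnetic field, is described by the Hamiltonian
\begin{equation}\label{H}
H=\frac12\sum_{j=1}^n\big(p_j+gA(x_j)\big)^2+V(x)+H_f
\end{equation}
on $\cH=L^2(\RR^{3n})\otimes\cF$. One expects two kinds of long-time behaviour.
Either the system settles into a bound state and radiates the rest of its
energy (Rayleigh scattering), or it breaks up, as in the photoelectric effect
and in bremsstrahlung. In the second case the ejected electrons should move
freely, accompanied by infinitely many soft photons.

The known local decay estimates say that some constituent of the system leaves
every bounded region. They do not say what stays behind, since the departure of
one photon is enough to satisfy them. The known completeness theorems for atoms
concern energies below the ionization threshold, where the electrons are
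exponentially localized from the outset. In this paper we treat arbitrary
initial states at energies where both kinds of behaviour occur.

We first fix the notation. The units are $\hbar=c=m=1$, so that $g^2$ is
proportional to the fine-structure constant. We write $x=(x_1,\dots,x_n)$,
$p_j=-i\nabla_{x_j}$, $v_j=p_j+gA(x_j)$ and $v=(v_1,\dots,v_n)$. The potential
$V$ is real and infinitesimally bounded relative to $\Delta$. For the photon
momentum we use polar coordinates, $k=\om\nu$. The one-photon space is then
$\fh=L^2((0,\infty),d\om;\mathfrak k)$, where $\mathfrak k$ is the space of
square integrable complex tangent vector fields on $S^2$. The Fock space over
$\fh$ is $\cF$, its vacuum is $\Om$, and $H_f=d\Gamma(\om)$, $P_f=d\Gamma(k)$,
$N=d\Gamma(1)$. With $\phi(f)=a(f)+a^*(f)$ and $e_\perp=e-(e\cdot\nu)\nu$, the
vector potential is
\[
A(y)=\phi(G_y),\qquad
e\cdot G_y=\om^{1/2}\kappa(\om)e^{-i\om\nu\cdot y}e_\perp\quad(e\in\RR^3).
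\]
The ultraviolet cut-off $\kappa$ is a real Schwartz function with
$\kappa(0)\ne0$. Thus there is no infrared regularization. For all $g$, the
operator $H$ is bounded below and self-adjoint on $D(-\Delta+H_f)$
\cite{Hi,HH}. We set
\[
\psi_t=e^{-itH}\psi,\qquad E_0=\inf\sigma(H),\qquad E_*=E_0+\tfrac12 .
\]
Below $E_*$ the electrons are slower than light. In physical units
$E_*-E_0$ is about $255$ keV.

Let $\cH_{pp}$ be the closed span of the eigenvectors of $H$, and let
$W(f)=e^{a^*(f)-a(f)}$ and $f_t=e^{-it\om}f$. The Rayleigh wave operator is the
isometry $\Om_+:\cH_{pp}\otimes\cF\to\cH$ given by
\begin{equation}\label{Om}
\Om_+\big(\vp\otimes W(f)\Om\big)=\lim_{t\to\infty}e^{itH}W(f_t)e^{-itH}\vp
\end{equation}
(see Section \ref{s:as}). Its range consists of the states which turn into a
bound state and finitely many free photons. Our first result is the following

\begin{theorem}\label{T1}
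Let $n$, $V$ and $g$ be arbitrary, and let $\psi\in\Ran\one(H<E_*)$. Then
\begin{align*}
\psi\in\Ran\Om_+&\iff
\lim_{R\to\infty}\ \sup_{t\ge0}\|\one(|x|>R)\psi_t\|=0,\\
\psi\perp\Ran\Om_+&\iff
\lim_{T\to\infty}\frac1T\int_0^T\|\one(|x|\le R)\psi_t\|^2dt=0
\quad\text{for all }R.
\end{align*}
\end{theorem}

This is the counterpart in QED of the theorem of Ruelle, Amrein, Georgescu and
Enss \cite{Ru,AG,En}. It assumes neither decay of $V$ or of the eigenvectors,
nor Fermi's golden rule, nor a bound on the photon number. If $V$ is symmetric,
it restricts to the fermionic subspace.

The second result describes the ionized states of one electron. We assume that
$n=1$, that $V$ is $C^1$ outside a ball, and that for some $\mu\in(0,1]$
\begin{equation}\label{V}
V(x)\to0,\qquad \nabla V(x)=O(|x|^{-1-\mu})\qquad(|x|\to\infty).
\end{equation}
The operator $H^0=H-V$ commutes with the total momentum $P=p+P_f$. Let $E(P)$
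be the bottom of its spectrum at momentum $P$, that is, the energy of a dressed
electron. The ionization threshold is $\Sigma=\inf\sigma(H^0)$. We denote by
$a_+(f)$ and $H_f^+$ the annihilation operators and the energy of the outgoing
radiation (Section \ref{s:as}). Let $\fh_0\subset\fh$ consist of the smooth
functions with compact support in $(0,\infty)\times S^2$.

\begin{theorem}\label{T2}
There is $g_0>0$, depending only on $\kappa$, with the following property. Let
$n=1$ and $0<|g|\le g_0$, assume \eqref{V}, and put
$\lambda_*=\min(E_*,\Sigma+\frac1{20})$. Then, on $\Ran\one(H<\lambda_*)$:
\begin{itemize}
\item[(a)] There is a triple $u_+$ of commuting self-adjoint operators, the
asymptotic velocity, such that $e^{itH}F(x/t)e^{-itH}\to F(u_+)$ strongly as
$t\to\infty$, for all bounded continuous $F$. It commutes with $H$, satisfies
$|u_+|<1$, and vanishes on $\Ran\Om_+$.
\item[(b)] On $(\Ran\Om_+)^\perp$ there is a momentum $P_+$, with
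$|P_+|<\frac13$, such that
\begin{equation}\label{Einstein}
u_+=\nabla E(P_+),\qquad H=E(P_+)+H_f^+ .
\end{equation}
\item[(c)] Let $f\in\fh_0$ and $f^T(\om)=T^{1/2}f(T\om)$. For a dense set of
$\psi$, weakly as $T\to\infty$,
\begin{equation}\label{BN}
a_+(f^T)\psi\to g\kappa(0)
\Big\la f,\frac{(u_+)_\perp}{\om^{1/2}(1-\nu\cdot u_+)}\Big\ra\psi .
\end{equation}
On the subspace $u_+\ne0$ the number of outgoing photons is infinite with
probability one.
\item[(d)] If also $V(x)=O(|x|^{-1-\mu})$, then $e^{itH^0}e^{-itH}$ converges
strongly on the subspace $u_+\neq0$. The limit maps it unitarily onto the
subspace of states with $H^0<\lambda_*$ and non-zero asymptotic velocity
for $H^0$.
\end{itemize}
\end{theorem}

Equation \eqref{Einstein} is the exact form of Einstein's photoelectric
equation. In an ionized state, all the energy is carried by the outgoing
radiation and by an electron on its mass shell. The theorem has the following
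spectral consequence.

\begin{corollary}\label{C}
Under the assumptions of Theorem \ref{T2}, $H$ has no singular continuous
spectrum below $\lambda_*$. If $V(x)=-Z/|x|$ with $0<Z\le0.9$, then $H$ has no
singular continuous spectrum at all.
\end{corollary}

In our units hydrogen has $Z\approx1/137$.

\begin{remark}
Theorem \ref{T2} falls short of full asymptotic completeness in three respects.
We do not exclude ionized states with $P_+=0$, in which the electron leaves
with exactly the threshold energy. We do not construct a Dollard modification
of (d) for Coulomb tails. We do not show that $P_+$ and the outgoing field form
a complete set of observables.
\end{remark}

At small coupling, absolute continuity and local decay were proven in
\cite{BFS,BFSS} away from the ground state energy and the thresholds. The
neighbourhood of the ground state energy was treated by Fr\"ohlich, Griesemer
and Sigal \cite{FGSi1,FGSi2}, whose work is our starting point; see also
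\cite{BF}, and \cite{CFFS} for the free electron. Asymptotic fields above the
ionization threshold were constructed in \cite{FGS1}. Completeness of Rayleigh
scattering is known for massive bosons \cite{DG}, with an infrared cut-off
\cite{FGS2}, and for the weakly coupled spin-boson model \cite{DK,DGK,FS}. For
massless atomic models, the results of \cite{Ge,FS} and the one announced in
\cite{GK} are conditional on control of the soft photons. States below the
ionization threshold are uniformly localized \cite{Gr}, so for energies below
$E_*$ Theorem \ref{T1} contains that problem as a special case. Compton
scattering with an infrared cut-off is treated in \cite{FGS3}. Without the
cut-off, and for $V=0$, a subspace of scattering states with an asymptotic
velocity and a Bloch-Nordsieck cloud \cite{BN} was constructed in \cite{CFP}.
The photoelectric effect was analysed to leading order in the coupling in
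\cite{BKZ,GZ}. We know of no earlier result which describes the evolution of
all states in an energy interval above the ionization threshold.

The proof has three parts. In the first we bound the soft photons. We split
photon states into incoming and outgoing ones, in the manner of Enss \cite{En}.
Photons of wavelength $2^l$ near the atom are produced by electrons at
distances of order $2^l$. The fractions of time spent at these distances add up
to at most one. This replaces exponential localization, and it shows that the
time-averaged state near the nuclei is a mixture of eigenvectors.

In the second part we show that an eigenvector, once reached, survives the
radiation around it. The errors at different wavelengths are only square
summable, so we use a bilinear estimate in place of Cook's method. This gives
Theorem \ref{T1}.

In the third part we use that asymptotic electron observables commute with the
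outgoing field. It is therefore enough to determine them on ionized states
which radiate almost no energy. In such states the electron is on its mass
shell, and a virial identity fixes its motion. This gives Theorem \ref{T2}.

We write $X\ls Y$ for $X\le CY$, and $\la s\ra=(1+s^2)^{1/2}$. The exponent $m$
in decay estimates is arbitrary. The form domain of $H$ is $\cQ$, and
\[
\|u\|_T^2=\frac1T\int_0^T\|u(t)\|^2dt .
\]
Some standard formulas on Fock space are collected in the Supplement.

\section{Propagation of Electrons and Photons}\label{s:prop}

We begin with a maximal velocity bound. An integrated bound of this kind is
proven in \cite{FGS1}. We need one in operator norm, which we obtain by the
method of Combes and Thomas \cite{CT}.

\begin{lemma}\label{LC}
Let $\beta>0$ and $\chi\in C_0^\infty((-\infty,E_0+\beta^2/2))$. If
$X,Y\subset\RR^{3n}$ are at distance $d\ge\beta|t|$, then
$\|\one_Xe^{-itH}\chi(H)\one_Y\|\ls\la d\ra^{-m}$.
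\end{lemma}

\begin{proof}
Choose $0<b<b'<\beta$ such that $\chi$ is supported below $E_0+b^2/2$. Let
$f(x)$ be real and smooth, with $f$ and its derivatives bounded and
$|\nabla f|\le1$. Put $v_f=\rRe(\nabla f\cdot v)$. From
$e^{\mp ibf}He^{\pm ibf}\ge E_0$ we get $\pm v_f\le(H-E_0)/b+b/2$.

Let $\rRe z\le E_0+b^2/2$ and $\eta=|\mathrm{Im}\,z|/b'$. For a unit vector
$u\in D(H)$ put
\[
w=e^{\eta f}(H-z)e^{-\eta f}u=\big(H+i\eta v_f-\tfrac12\eta^2|\nabla f|^2-z\big)u.
\]
The real part of $\la u,w\ra$ gives
$\la u,(H-E_0)u\ra\le(b^2+\eta^2)/2+\|w\|$. The imaginary part then gives
$|\mathrm{Im}\,z|\le\|w\|+\eta(b+\eta^2/2b+\|w\|/b)$. Hence
$\|w\|\gtrsim|\mathrm{Im}\,z|$ if $|\mathrm{Im}\,z|$ is small. Letting $f$
approximate $\min(\mathrm{dist}(x,Y),d)$, we obtain
\[
\|\one_X(H-z)^{-1}\one_Y\|\ls|\mathrm{Im}\,z|^{-1}e^{-d|\mathrm{Im}\,z|/b'} .
\]
Apply the Helffer-Sj\"ostrand formula to $e^{-itz}\tilde\chi(z)$, where
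$\tilde\chi$ is an almost analytic extension of $\chi$ supported close to
$\operatorname{supp}\chi$. It bounds the norm in question by
$C\int_0^1y^me^{-yd(1/b'-1/\beta)}dy$.
\end{proof}

Whenever we consider states of energy at most $\lambda<E_*$, we fix $\beta<1$
and $\chi$ as in the lemma, with $0\le\chi\le1$ and $\chi=1$ near
$[E_0,\lambda]$.

To locate photons we embed $\fh$ in $\tilde\fh=L^2(\RR,d\om;\mathfrak k)$, as in
\cite{Ge}, and use the self-adjoint operator $r=i\partial_\om$. The free
evolution $e^{-it\om}$ increases $r$ by $t$. Fix smooth real functions
$\zeta_l$, $l\ge0$, with $\sum_l\zeta_l^2=1$ on $(0,\infty)$. We take
$\zeta_0$ supported in $(\frac12,\infty)$, and $\zeta_l(\om)=\zeta(2^l\om)$ for
$l\ge1$, with $\zeta$ supported in $(\frac12,2)$.

Let $\mathbf a\psi$ be the function $k\mapsto a(k)\psi$, and put
$a_l=\zeta_l\mathbf a:\cQ\to\tilde\fh\otimes\cH$. Then
$\sum_l2^{-l}\|a_l\psi\|^2\le2\la\psi,H_f\psi\ra$. With
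$J=g\sum_jG_{x_j}\cdot v_j$, the pull-through formula reads
\begin{equation}\label{pull}
a_l\psi_t=e^{-it(H+\om)}a_l\psi-i\int_0^te^{-is(H+\om)}\zeta_lJ\psi_{t-s}\,ds .
\end{equation}
The operator $\zeta_lJ$ has norm $O(2^{-l})$ from $\cQ$ to
$\tilde\fh\otimes\cH$, and from $D(H)$ to $\tilde\fh\otimes\cQ$. In particular
\begin{equation}\label{triv}
\|a_l\psi_t\|\le\|a_l\psi\|+C2^{-l}|t|\,\|\psi\|_\cQ .
\end{equation}

Lemma \ref{LC} applies only to $\chi(H)a_l\psi$. To treat the remainder, let
$\psi\in\Ran\one(H\le\lambda)$ and consider
$w(\tau)=(1-\chi(H))e^{-i\tau(H+\om)}a_l\psi_{-\tau}$. The Fourier transform of
$w$ vanishes near the origin. Hence $w(0)$ is the integral of $w'$ against a
bounded, rapidly decreasing kernel. By \eqref{pull}, there is such a kernel
$k_\chi$ with
\begin{equation}\label{high}
(1-\chi(H))a_l\psi=\int k_\chi(\tau)(1-\chi(H))e^{-i\tau(H+\om)}
\zeta_lJ\psi_{-\tau}\,d\tau=O(2^{-l})\|\psi\| .
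\end{equation}

We call $\psi$ \emph{regular} if $\psi=\chi_0(H)\psi'$, where
$\chi_0\in C_0^\infty((-\infty,E_*))$ and $\psi'\in D(H)\cap D(N^{1/2})$ has
compact support in $x$. Regular vectors are dense in $\Ran\one(H<E_*)$, and by
\eqref{triv} they lie in $D(N^{1/2})$. For each of them there is $\beta<1$ such
that
\begin{equation}\label{cone}
\|\la x\ra^m\one(|x|\ge\beta t)B\psi_t\|=O(t^{-\infty}),\qquad
B\in\{1,v,H_f^{1/2}\}.
\end{equation}
For $B=1$ this follows from Lemma \ref{LC}. The other cases follow from the
inequality
$\|Bh\psi_t\|^2\ls\rRe\la h\psi_t,h(H+C)\psi_t\ra+\|(\nabla h)\psi_t\|^2$,
valid for smooth cut-offs $h(x)$.

\section{Asymptotic Fields}\label{s:as}

In this section we recall the construction of the outgoing field (cf.\
\cite{FGS1}) and the splitting of the energy which it induces (cf.\
\cite{FMS}). We then derive the reduction used for Theorem \ref{T2}.

Let $\fh_c\subset\fh$ consist of the functions with compact support in
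$\om\in(0,\infty)$. Let $\cH_+$ be the closed subspace on which the strong
limits
\[
W_+(f)=\lim_{t\to\infty}e^{itH}W(f_t)e^{-itH},\qquad f\in\fh_c,
\]
exist. It is invariant under $e^{itH}$ and $W_+(f)$. The $W_+(f)$ satisfy the
Weyl relations on it, and $e^{itH}W_+(f)e^{-itH}=W_+(f_{-t})$.

\begin{lemma}
The space $\cH_+$ contains $\Ran\one(H<E_*)$ and $\cH_{pp}$. The limit
\eqref{Om} exists for all $f\in\fh$ and defines an isometry.
\end{lemma}

\begin{proof}
By \eqref{S1} and conservation of energy, it suffices to take $f\in\fh_0$. The
derivative of $e^{itH}W(f_t)\psi_t$ has norm at most
$\sum_j\|(b_t(x_j)\cdot v_j+\frac12b_t(x_j)^2)\psi_t\|$, where
$b_t(y)=2g\rRe\la G_y,f_t\ra$. This free wave satisfies
$|b_t(y)|\ls\la t\ra^{-1}\la t-|y|\ra^{-m}$. For regular $\psi$ the derivative
is integrable by \eqref{cone}. For an eigenvector it is integrable by the
Schwarz inequality, since $\sup_y\int_0^\infty\la t\ra^2|b_t(y)|^2dt<\infty$.
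Finally, $W(f_t)\to e^{-\|f\|^2/2}$ weakly, by \eqref{S2}. This gives the
isometry and the extension to all $f\in\fh$.
\end{proof}

The range of $\Om_+$ is invariant under $e^{itH}$ and $W_+(f)$. Hence so is
$\cH_\ion=\cH_+\ominus\Ran\Om_+$. For $\psi\in\cH_+\cap D(H)$ and $f\in\fh_c$,
the norm $\|\phi(f_t)^2\psi_t\|$ is bounded in $t$. We may therefore
differentiate in $f$ under the limit, and the annihilation operators of the
representation $W_+$ satisfy
\begin{equation}\label{a+}
a_+(f)\psi=\lim_{t\to\infty}e^{itH}a(f_t)\psi_t .
\end{equation}

Fix $\sigma>0$. If $f$ is supported in $\om\ge\sigma$, then $a_+(f)$ lowers the
energy by at least $\sigma$. So every non-zero subspace invariant under
$e^{itH}$ and these $W_+(f)$ contains a vector annihilated by all these
$a_+(f)$. It follows that the modes $\om\ge\sigma$ are in a multiple of the
Fock representation:
\begin{equation}\label{split}
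\cH_+=\cK_\sigma\otimes\cF_{\ge\sigma},\qquad
H=H_{(\sigma)}\otimes\one+\one\otimes H_f,\qquad H_{(\sigma)}\ge E_0 .
\end{equation}
The operators $H_{(\sigma)}\otimes\one$ commute with each other and decrease as
$\sigma\downarrow0$. Their limit $H_e\ge E_0$ commutes with $H$ and with all
$W_+(f)$. The energy of the outgoing radiation is $H_f^+=H-H_e$, the limit of
the second term in \eqref{split}.

A \emph{radiationless sequence} of energy $\lambda_0<E_*$ is a sequence of unit
vectors $\psi^i\in\cH_\ion$ which lie in the spectral subspaces
$\{|H-\lambda_0|\le\eps_i,\ H_f^+\le\eps_i\}$, where $\eps_i\to0$.

\begin{lemma}\label{red}
Let $Y$ be a bounded self-adjoint operator on $\cH_+$ which commutes with $H$
and all $W_+(f)$. Let $I\subset(-\infty,E_*)$ be a compact interval. If
$Y\psi^i\to0$ for every radiationless sequence with energy in $I$, then $Y=0$
on $\cH_\ion\cap\Ran\one(H_e\in I)$.
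\end{lemma}

\begin{proof}
In \eqref{split}, $Y$ acts on the first factor, so it commutes with $H_e$. It
preserves $\cH_{pp}$, hence $\Ran\Om_+$ and $\cH_\ion$. If the claim fails, then
for some $\delta>0$ the subspace of $\cH_\ion$ on which $|Y|\ge\delta$ and
$H_e\in I$ is non-zero. It has the form $\cM_\sigma\otimes\cF_{\ge\sigma}$. Let
$\lambda_0$ be in the spectrum of $H_e$ on it, and let $\eps>0$. For small
$\sigma$ there is a unit vector in $\cM_\sigma\otimes\Om$ in the spectral
subspace $\{|H_e-\lambda_0|\le\eps,\ H_{(\sigma)}-H_e\le\eps\}$. On it
$H=H_{(\sigma)}$. Letting $\eps\to0$, we get a radiationless sequence with
$\|Y\psi^i\|\ge\delta$.
\end{proof}

\section{Pauli-Fierz Transform and Soft Photon Bounds}\label{s:PF}

We use a variant of the generalized Pauli-Fierz transform of \cite{Si,FGSi2}.
Let $h_0\in C_0^\infty(\RR^3)$ be real and equal to $1$ near the origin. Put
\[
F_x=g\,\om^{1/2}\kappa(\om)\sum_j(x_j)_\perp h_0(\om x_j),\qquad
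U=e^{i\phi(F_x)} .
\]
The function $F_x$ is real, and $\la F_x,G_y\ra$ is real by the symmetry
$\nu\to-\nu$. Hence
\[
H^{PF}:=UHU^*=\frac12\sum_{\alpha=1}^{3n}J_\alpha^2+V+\|\om^{1/2}F_x\|^2
+\phi(-i\om F_x)+H_f,\qquad J_\alpha=p_\alpha+\phi(\Phi_\alpha(x)).
\]
Here $\Phi_1,\dots,\Phi_{3n}$ are the components of $gG_{x_j}-\nabla_{x_j}F_x$.
We also set $J_0=1$ and
$\Phi_0=-i\om F_x-\frac i2\sum_{\alpha\ge1}\partial_\alpha\Phi_\alpha$.

The operator $U$ commutes with $x$ and preserves $D(H)$. So Section
\ref{s:prop} applies to $H^{PF}$, with $J=\sum_{\alpha\ge0}\Phi_\alpha(x)J_\alpha$.
Moreover $UW(f_t)U^*-W(f_t)\to0$ strongly, so $U$ maps the range of $\Om_+$ for
$H$ onto that for $H^{PF}$. It is thus enough to prove Theorem \ref{T1} for
$H^{PF}$. \emph{In this section and the next, $H$ stands for $H^{PF}$.}

Each $\Phi_\alpha$ is a sum of terms $\om^{1/2}\kappa_1(\om)\Phi(\om x_j,\nu)$
with $\kappa_1$ a Schwartz function. Here $\Phi(0,\nu)=0$, and $\Phi(z,\nu)$ is
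the sum of a multiple of $e^{-i\nu\cdot z}$ and a smooth function of compact
support in $z$. Rescaling $\om$ and integrating by parts, we find for $d\ge0$
\begin{equation}\label{coup}
\|\one(|r|\ge|x|+d)\zeta_l\Phi_\alpha(x)\|\ls
2^{-l}\min(1,2^{-l}|x|)\,\la2^{-l}d\ra^{-m}.
\end{equation}
With $d=0$, the same bound holds without the characteristic function.

Fix a regular unit vector $\psi$ and define
\[
\varrho_l(x)=\frac{2^{-l}|x|}{1+4^{-l}|x|^2},\qquad
p_l(T)^2=4^{-l}+\sum_\alpha\|\varrho_lJ_\alpha\psi_t\|_T^2 .
\]
The function $\sum_l\varrho_l^2$ is bounded. Therefore, however the electrons
move,
\begin{equation}\label{sum}
\sup_T\sum_lp_l(T)^2<\infty .
\end{equation}
Put $w_l=(1+2^{-l}|x|+2^{-l}|r|)^{-3}$. Below, $\eps_l(T)$ denotes a sequence
which is bounded in $\ell^2$ and tends to zero in $\ell^2$ as $T\to\infty$.

\begin{proposition}\label{soft}
With constants independent of $l$, $T$, $b\ge1$ and $\rho\ge0$:
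\begin{itemize}
\item[(i)] $\|w_la_l\psi_t\|_T\ls p_l(T)+\eps_l(T)$.
\item[(ii)] $\|\one(|x|\le2^l)\one(r\le-b2^l)a_l\psi_t\|_T
\ls b^{-1}p_l(T)+2^{-l}+\eps_l(T)$.
\item[(iii)] $\|\one(|x|\le2^l)\one(r\le\rho)a_l\psi_t\|_T\le Cp_l(T)+o(1)$ as
$T\to\infty$, for fixed $l$ and $\rho$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(iv)] Given $l$, $h\in C_0^\infty(\RR^{3n})$ and $\delta>0$, there is a
finite rank projection $\Pi$ on $\tilde\fh$ such that
$\limsup_T\|(1-\Pi)h\one(r\le\rho)a_l\psi_t\|_T\le\delta$ for all $\rho\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $R\ge2^l$, $s\ge0$ and $R_s=R+\beta(s+2^l)$. By Lemma \ref{LC}, a cut-off
$|x|\le R$ to the left of $\chi(H)e^{\mp isH}$ allows us to insert the cut-off
$|x|\le R_s$ to its right. In that region
$\min(1,2^{-l}|x|)\le2^{1-l}R_s\varrho_l(x)$. So \eqref{coup} gives, for all
$\rho'\in\RR$,
\begin{multline}\label{core}
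\|\one(|x|\le R)\one(\pm r\le\rho')\chi(H)e^{\mp is(H+\om)}\zeta_lJ\psi_{t'}\|\\
\ls4^{-l}R_s\big\la2^{-l}(s-R_s-\rho')_+\big\ra^{-m}
\sum_\alpha\|\varrho_lJ_\alpha\psi_{t'}\|+2^{-l}(s+2^l)^{-m}.
\end{multline}
Since $\beta<1$, the right side is integrable in $s$.

By \eqref{high}, in (i)--(iii) we may replace $a_l$ by $\chi(H)a_l$. Insert
\eqref{pull}. On $r\le\rho'$ its first term is bounded by
$\|\one(r\le\rho'-t)a_l\psi\|$. This tends to zero as $t\to\infty$ and is
dominated by the $\ell^2$ sequence $\|a_l\psi\|$, so it contributes
$\eps_l(T)$. To the integral we apply \eqref{core} with the upper sign, and
Minkowski's inequality. For $R=\rho'=b2^l$ we get $Cb^2p_l(T)$, and summing
over dyadic $b$ proves (i). The choice $R=2^l$, $\rho'=-b2^l$ proves (ii). The
choice $R=2^l$, $\rho'=0$ bounds the part $r\le0$ in (iii).

For the part $0<r\le\rho$ we use \eqref{pull} towards the future:
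\[
a_l\psi_t=e^{i\tau(H+\om)}a_l\psi_{t+\tau}
+i\int_0^\tau e^{is(H+\om)}\zeta_lJ\psi_{t+s}\,ds .
\]
By \eqref{core} with the lower sign and $\rho'=0$, the integral contributes
$Cp_l(T)+o(1)$, with $C$ independent of $\tau$. The first term contributes at
most $\|\one(\tau<r\le\tau+\rho)a_l\psi_t\|_T+o(1)$. The square of this norm,
averaged over $\tau\in[0,\tau_0]$, is $O(2^l\rho/\tau_0)$. Letting $T\to\infty$
and then $\tau_0\to\infty$ proves (iii).

For (iv) we use the same decomposition. The terms without integrals are
negligible, as just shown. By \eqref{core} and Lemma \ref{LC}, the two
integrals change by an arbitrarily small amount if we restrict $s$, and the
position $x$ in $J$, to large compact sets. The same is true of \eqref{high}.
Indeed, if $h'$ is a smooth cut-off to $|x|\ge d$, then $[H,h']=O(1/d)$ from
$\cQ$ to $\cH$. Hence $h(1-\chi(H))e^{-i\tau H}h'=O(\la\tau\ra/d)$ on $\cQ$, for
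large $d$. After these restrictions the photon wave functions which occur are
$\one(r\in I)e^{is\om}\zeta_l\Phi_\alpha(x)$, with $I$ an interval and $s,x$
bounded. They form a precompact subset of $\tilde\fh$, which proves (iv).
\end{proof}

\section{Proof of Theorem \ref{T1}}

Since $W(f_t)$ commutes with $x$, the vectors in $\Ran\Om_+$ are uniformly
localized for $t\ge0$. Let $\Pi_+$ be the projection onto $\Ran\Om_+$. We shall
prove that
\begin{equation}\label{goal}
\limsup_{T\to\infty}\|h\psi_t\|_T^2\le\|\Pi_+\psi\|^2
\end{equation}
for every regular unit vector $\psi$ and every $h\in C_0^\infty(\RR^{3n})$ with
$0\le h\le1$. By density, \eqref{goal} then holds on $\Ran\one(H<E_*)$. This
gives both implications from left to right. The converse implications follow
by writing $\psi=\Pi_+\psi+(1-\Pi_+)\psi$, since no non-zero vector has both
properties on the right.

We let $T\to\infty$ along a sequence which realizes the upper limit in
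\eqref{goal}, and along which each $p_l(T)$ has a limit $p_l$. By \eqref{sum},
$\sum_lp_l^2<\infty$.

We move the outgoing photons into a second Fock space, using a partition of
unity as in \cite{DG}. Fix $M\ge2$, and let $l_T$ be the largest $l$ with
$2^l\le MT$. Define on $\fh$
\[
q(s)=\sum_{l\le l_T}\zeta_l\one(r\ge s-M2^l)\zeta_l=e^{-is\om}q(0)e^{is\om},
\qquad j_\infty=\big(2q(0)-q(0)^2\big)^{1/2}.
\]
Then $0\le q(s)\le1$, and $j_sf=\big((1-q(s))f,\,j_\infty e^{is\om}f\big)$ is an
isometry from $\fh$ to $\fh\oplus\fh$. Put
\[
\Psi_s=\Gamma(j_s)\psi_{t+s}\in\cH\otimes\cF,\qquad
\gamma_{T,\rho}=\frac1T\int_0^T\Tr_\cF|\Psi_\rho\ra\la\Psi_\rho|\,dt .
\]
The partial trace is over the second factor. Passing to subsequences, we
define the weak-$*$ limit
\[
\gamma=\lim_{\rho_0\to\infty}\ \lim_{T\to\infty}\
\frac1{\rho_0}\int_{\rho_0}^{2\rho_0}\gamma_{T,\rho}\,d\rho .
\]
It is a positive trace class operator on $\cH$.

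\begin{lemma}\label{mass}
Let $\delta>0$. If $M$ is large, then
$\Tr\gamma\ge\lim_T\|h\psi_t\|_T^2-\delta$.
\end{lemma}

\begin{proof}
Let $\Pi$ be a projection on $\fh$. In $h\Psi_\rho$, the expected number of
photons of the first factor outside $\Ran\Pi$ is
$\|(1-\Pi)h(1-q(\rho))\mathbf a\psi_{t+\rho}\|^2$. We have
\[
(1-q(\rho))\mathbf a=\sum_{l\le l_T}\zeta_l\one(r<\rho-M2^l)a_l
+\sum_{l>l_T}\zeta_la_l,
\]
and $\|\sum\zeta_lu_l\|^2\le\sum\|u_l\|^2$. We take the norm $\|\cdot\|_T$, let
$T\to\infty$ and then $\rho\to\infty$, and divide the indices into four groups.
\begin{itemize}
\item The indices $l>l_T$ contribute $O(1/M)$, by \eqref{triv}.
\item The indices $l\le l_T$ with $M2^l\ge2\rho$ contribute $O(1/M)$, by
Proposition \ref{soft}(ii) and \eqref{sum}.
\item The indices $l>l_0$ with $M2^l<2\rho$ contribute
$C(\sum_{l>l_0}p_l^2)^{1/2}$ for large $l_0$, by (iii).
\item The indices $l\le l_0$ contribute as little as we wish, for a suitable
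finite rank $\Pi$ independent of $\rho$, by (iv).
\end{itemize}
So the number of photons outside $\Ran\Pi$ can be made small. The same bounds,
with the energy bound for $l\le l_0$, show that the expected total number is
bounded. The expectation of $-\Delta$ is bounded as well. Hence there is a
finite rank projection $\Pi'=\Pi_p\otimes\Gamma(\Pi)\one(N\le N_0)$ such that
$\Tr\big((1-\Pi')h\gamma_{T,\rho}h\big)\le\delta$ in the limit. The claim
follows, because $\Tr h\gamma_{T,\rho}h=\|h\psi_{t+\rho}\|_T^2$.
\end{proof}

Next we compare the evolution of $\Psi_s$ with that generated by
$H\otimes\one$. By \eqref{S3}, $i\partial_s\Psi_s=H'\Psi_s$ in the weak sense.
Here $H'$ arises from $H\otimes\one$ on replacing each coupling function $\Phi$
by $j_s\Phi$. Put $d_\alpha=j_s\Phi_\alpha-(\Phi_\alpha,0)$, $J_0'=1$, and
$J_\alpha'=J_\alpha+\phi(d_\alpha)$ for $\alpha\ge1$. Normal ordering gives
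\[
H'-H\otimes\one=\sum_{\alpha\ge0}\big(J_\alpha a(d_\alpha)+a^*(d_\alpha)J'_\alpha\big)
+\frac12\sum_{\alpha\ge1}\big(a(d_\alpha)^2-a^*(d_\alpha)^2\big).
\]
The scalar terms cancel because $\|j_s\Phi_\alpha\|=\|\Phi_\alpha\|$.

Let $\eta_s\in D(H)$ be a differentiable path with $\|\eta_s\|\le1$. Let
$\Theta=\la\eta_\rho|\Psi_\rho\in\cF$ be the partial scalar product, and put
$\Xi_s=\eta_s\otimes\Theta$. Then $\la\Xi_\rho,\Psi_\rho\ra=\|\Theta\|^2$, and
the average of this number over $t\in[0,T]$ is
$\la\eta_\rho,\gamma_{T,\rho}\eta_\rho\ra$. Moreover,
\begin{align}
i\partial_s\la\Xi_s,\Psi_s\ra&=\la(H-i\partial_s)\eta_s\otimes\Theta,\Psi_s\ra+\cE,
\label{der}\\
\cE&=\sum_{\alpha\ge0}\Big(\la J_\alpha\Xi_s,a(d_\alpha)\Psi_s\ra
+\la a(d_\alpha)\Xi_s,\Gamma(j_s)J_\alpha\psi_{t+s}\ra\Big)\notag\\
&\quad+\frac12\sum_{\alpha\ge1}\Big(\la a^*(d_\alpha)\Xi_s,a(d_\alpha)\Psi_s\ra
-\la a(d_\alpha)\Xi_s,a^*(d_\alpha)\Psi_s\ra\Big).\notag
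\end{align}
Every term of $\cE$ is an integral over the electron position, and every term
contains an annihilation operator. These operators can be moved onto $\eta_s$
and $\psi$. Put
\[
f_y=q(s)\Phi_\alpha(y),\qquad f'_y=(2-q(\rho))e^{i(s-\rho)\om}f_y .
\]
By \eqref{S3},
\begin{equation}\label{ann}
\begin{split}
a(d_\alpha)\Psi_s&=\Gamma(j_s)a(f_x)\psi_{t+s},\\
(a(d_\alpha)\Xi_s)(y)&=-a(f_y)\eta_s(y)\otimes\Theta
+\eta_s(y)\otimes\la\eta_\rho|\Gamma(j_\rho)a(f'_y)\psi_{t+\rho}.
\end{split}
\end{equation}
Also $\|d_\alpha\|^2=2\la\Phi_\alpha,q(s)\Phi_\alpha\ra$.

From now on constants may depend on $M$. Let $f$ stand for $f_y$ or $f_y'$. By
\eqref{coup}, $\|(1+\om^{-1/2})f\|$ and $\|d_\alpha(y)\|$ are uniformly bounded,
and $\zeta_lf=0$ for $l>l_T+2$. Fix $\beta'\in(\max(\beta,\frac12),1)$. For
$s\ge\rho/2\ge1$ and $|y|\le\beta's$ we have
\begin{equation}\label{f}
\|\la2^{-l}r\ra^3\zeta_lf\|\ls4^{-l}|y|\la2^{-l}s\ra^{-m},\qquad
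\|d_\alpha(y)\|\ls|y|s^{-2}.
\end{equation}
Indeed, if $2^l\ll s$, then the set $r\ge s-M2^l$ is at a distance of order $s$
from $|r|\le|y|$, and \eqref{coup} gives the decay. Otherwise $|y|\ls2^l$ and no
decay is claimed. The cut-offs $\zeta_{l'}$ with $l'$ near $l$ are bounded in
the weighted norm, and the translation in $f_y'$ costs at most
$\la2^{-l}s\ra^3$.

\begin{lemma}\label{inv}
The operator $\gamma$ commutes with $H$.
\end{lemma}

\begin{proof}
Fix a unit vector $\eta\in D(H)$ and $\tau\in\RR$. Take
$\eta_s=e^{-i(s-\rho)H}\eta$ for $|s-\rho|\le|\tau|$. By \eqref{ann} and
\eqref{S1}, the region $|x|>R$ contributes to $\cE$ at most
$C\sum_B\|\one(|x|>R)B\eta_s\|$, where $B$ runs over the $J_\alpha$ and
$H_f^{1/2}$. This is small for large $R$. By \eqref{f}, the contribution of
$|x|\le R$ tends to zero as $\rho\to\infty$. Both statements are uniform in $t$
and $T$.

So \eqref{der} gives
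$\|\Theta\|^2\le\|\Theta\|\,\|\la e^{-i\tau H}\eta|\Psi_{\rho+\tau}\|+o(1)$.
Averaging over $t$ and $\rho$, we obtain
$\la\eta,\gamma\eta\ra\le\la e^{-i\tau H}\eta,\gamma e^{-i\tau H}\eta\ra$. As
$\eta$ and $\tau$ are arbitrary, equality holds.
\end{proof}

Since $\gamma$ is compact, it follows that
$\gamma=\sum c_\vp|\vp\ra\la\vp|$, where $c_\vp>0$ and the $\vp$ are orthonormal
eigenvectors of $H$. Let $\Pi_\vp$ be the projection onto
$\Om_+(\vp\otimes\cF)$.

\begin{lemma}\label{stab}
For each of these eigenvectors, $c_\vp\le\|\Pi_\vp\psi\|^2$.
\end{lemma}

\begin{proof}
The form $\|w_la_l\cdot\|^2$ is the supremum of the bounded forms
$\|\one(N\le N_0)w_la_l\cdot\|^2$. Hence it is lower semicontinuous under
weak-$*$ limits. Its value on $\gamma_{T,\rho}$ is
$\|w_l\zeta_l(1-q(\rho))\mathbf a\psi_{t+\rho}\|_T^2$, and the term with
$q(\rho)$ vanishes as $\rho\to\infty$. By Proposition \ref{soft}(i),
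$c_\vp\|w_la_l\vp\|^2\ls p_l^2$. Thus $\sum_l\|w_la_l\vp\|^2<\infty$.

For $u\in\cQ$ define
\[
\pi(s,u)=\sum_\alpha\Big\|\frac{|x|}s\one(|x|\le s)J_\alpha u\Big\|,\qquad
n(s,u)=\sum_l(2^{-l}s)^2\la2^{-l}s\ra^{-4}\|w_la_lu\| .
\]
Direct integration and Schur's test give
\begin{equation}\label{sq}
\int_1^\infty\pi(s,u)^2\frac{ds}s\ls\|u\|_\cQ^2,\qquad
\sup_sn(s,u)^2+\int_1^\infty n(s,u)^2\frac{ds}s\ls\sum_l\|w_la_lu\|^2 .
\end{equation}
Since $a(f)u=\sum_l\la\zeta_lf,a_lu\ra_{\tilde\fh}$, the bound \eqref{f} implies,
for $|y|\le\beta's$,
\begin{equation}\label{an}
|y|^{-1}\|\one(|x|\le s)a(f'_y)u\|+\big\||x|^{-1}\one(|x|\le\beta's)a(f_x)u\big\|
\ls s^{-2}n(s,u).
\end{equation}

Let $H\vp=E_\vp\vp$, and let $K$ be large. We follow $\la\Xi_s,\Psi_s\ra$ from
$s=\rho$ to $s=\infty$ in two stages.

\emph{The times $\rho\le s\le KT$.} Take $\eta_s=e^{-isE_\vp}h_1(x/s)\vp$, where
$h_1$ is a smooth cut-off which equals $1$ near $0$ and is supported in
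$|x|\le\frac12$. The vector $(H-i\partial_s)\eta_s$ is supported where $|x|$ is
comparable to $s$. So the first term of \eqref{der} is at most
$Cs^{-1}\pi(s,\vp)\pi(s,\psi_{t+s})$. By \eqref{ann} and \eqref{an},
\begin{align*}
|\la J_\alpha\Xi_s,a(d_\alpha)\Psi_s\ra|&\ls s^{-1}\pi(s,\vp)\,n(s,\psi_{t+s}),\\
|\la a(d_\alpha)\Xi_s,\Gamma(j_s)J_\alpha\psi_{t+s}\ra|&\ls
s^{-1}\big(n(s,\vp)\,\pi(s,\psi_{t+s})+\pi(s,\vp)\,n(s,\psi_{t+\rho})\big).
\end{align*}
In the remaining terms of $\cE$, each of the two factors carries $s^{-1}$. With
$Z(s)=\pi(s,\psi_{t+s})+n(s,\psi_{t+s})+n(s,\psi_{t+\rho})$ we obtain
\[
|\partial_s\la\Xi_s,\Psi_s\ra|\ls s^{-1}\big(\pi(s,\vp)+n(s,\vp)\big)Z(s)
+s^{-2}(1+Z(s))^2 .
\]
For $s\le KT$ we have $\|u(\cdot+s)\|_T^2\le(K+1)\|u\|^2_{(K+1)T}$. Hence
\eqref{sq}, Proposition \ref{soft}(i) and \eqref{sum} bound both
$\sup_s\|Z(s)\|_T$ and $\int_\rho^{KT}\|Z(s)\|_T^2\,ds/s$ by a constant $C_K$.
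By the Schwarz inequality, the change of $\la\Xi_s,\Psi_s\ra$ during this
stage, averaged over $t$, is at most
\[
C_K\Big(\int_\rho^\infty\big(\pi(s,\vp)+n(s,\vp)\big)^2\frac{ds}s\Big)^{1/2}
+\frac{C_K}\rho .
\]
This tends to zero as $\rho\to\infty$, uniformly in $T$.

\emph{The times $s\ge KT$.} We keep $\Theta$ and take
$\eta_s=e^{-isE_\vp}\vp$. The jump at $s=KT$ is $o(1)$ as $T\to\infty$. For
large $K$ we have $\beta(t+s)\le\beta's$. By \eqref{cone}, the region
$|x|>\beta's$ then contributes $O(s^{-2})$ to $\cE$. In the complementary region
we use \eqref{f}. For each of $u=\vp,\psi_{t+s},\psi_{t+\rho}$ we have
$\|w_la_lu\|\ls\la2^{-l}s\ra$, in the last two cases by \eqref{triv}. Therefore
\[
|\cE|\ls s^{-2}+\sum_{l\le l_T+2}2^{-l}\la2^{-l}s\ra^{-2}\ls Ts^{-2},
\]
with a constant independent of $K$. The change during this stage is
$O(1/K)+o(1)$.

It remains to identify the limit. On exponential vectors, $\Gamma(j_s)^*$ maps
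$\epsilon(f)\otimes\epsilon(f')$ to
$\epsilon\big((1-q(s))f+e^{-is\om}j_\infty f'\big)$. Since $q(s)\to0$ strongly,
\eqref{S2} and \eqref{Om} show that
\[
e^{is(H-E_\vp)}\Gamma(j_s)^*(\vp\otimes\Theta)\to
\Om_+\big(\vp\otimes\Gamma(j_\infty)\Theta\big).
\]
As $\Pi_\vp$ commutes with $H$, we get
$\lim_s|\la\Xi_s,\Psi_s\ra|\le\|\Theta\|\,\|\Pi_\vp\psi\|$. So $\|\Theta\|^2$
exceeds $\|\Pi_\vp\psi\|^2$ by at most twice the changes estimated above.
Average over $t$ and $\rho$, and let $T\to\infty$, $\rho_0\to\infty$ and
$K\to\infty$, in this order.
\end{proof}

The projections $\Pi_\vp$ are mutually orthogonal, so Lemma \ref{stab} gives
$\Tr\gamma\le\|\Pi_+\psi\|^2$. Together with Lemma \ref{mass} this proves
\eqref{goal}, and hence Theorem \ref{T1}.\qed

\section{The Free Electron}

From here on $n=1$, and $H$ is again the operator \eqref{H}. Conjugation with
$e^{ix\cdot P_f}$ turns $P$ into $-i\nabla_x$, and $H^0$ into the direct
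integral of the operators
\[
H^0(P)=\tfrac12v^2+H_f,\qquad v=P-P_f+gA(0),
\]
on $\cF$. The function $E(P)=\inf\sigma(H^0(P))$ is radial. We put
$X=H^0(P)-E(P)$.

\begin{proposition}\label{free}
If $|g|$ is small, depending only on $\kappa$, then:
\begin{itemize}
\item[(a)] On $|P|\le0.35$, $\nabla E$ is Lipschitz and
$\frac12\le\operatorname{Hess}E\le1$. Moreover $\Sigma=E(0)$, and
$E(P)>\Sigma+\frac1{20}$ for $|P|\ge0.33$.
\item[(b)] If $|P|\le0.34$, $|e|=1$ and $0<q\le0.01$, then
$\pm e\cdot(v-\nabla E(P))\le X/q+q/2$.
\item[(c)] Let $|P|\le\frac13$, $0<\sigma\le\frac1{20}$ and
$u\in\Ran\one(\sigma\le X\le4\sigma)$. Then
$\la u,H_f^{<80\sigma}u\ra\ge\sigma\|u\|^2/200$.
\end{itemize}
\end{proposition}

Here a superscript restricts the photon frequencies. Strict convexity of $E$
is due to Chen \cite{Ch} and to Fr\"ohlich and Pizzo \cite{FP}, in slightly
different settings, and we include a short proof for ours. The induction on the
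infrared cut-off is Pizzo's \cite{Pi}. Part (c) is close to the Mourre
estimates of \cite{FGSi1,CFFS}.

\begin{proof}
Let $H_s(P)$ and $v_s$ be defined with $A^{\ge s}$ in place of $A$. On
$\cF_{\ge s}\otimes\cF_{<s}$ we have $H_s(P)=h_s(P-P_f^{<s})+H_f^{<s}$, where
$h_s(P)$ is the corresponding operator on $\cF_{\ge s}$. Put
$e_s(P)=\inf\sigma(h_s(P))$ and $X_s=H_s(P)-e_s(P)$. We take $|P|\le\frac25$,
so that $e_s(P)\le P^2/2+Cg^2<\frac18$.

\emph{Step 1: the gap.} The function $e_s(P)-P^2/2$ is concave. Wherever
$e_s<\frac18$, approximate ground states have velocity less than $\frac12$. So
$\min(e_s,\frac18)$ is Lipschitz on $\RR^3$ with constant $\frac12$, and
therefore
\begin{equation}\label{Xs}
X_s\ge\tfrac12H_f^{<s}.
\end{equation}
For $0\le s'<s\le\infty$, let $G'$ be the restriction of $G_0$ to
$s'\le\om<s$. By transversality,
$H_{s'}-H_s=2g\rRe\big(v_s\cdot a(G')\big)+\frac12g^2\phi(G')^2$. Both
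$\|\om^{-1/2}G'\|^2$ and $\|G'\|$ are $O(\min(s,1))$, and $v_s^2\le2X_s+1$. By
\eqref{S1} and \eqref{Xs},
\begin{equation}\label{pert}
\pm(H_{s'}-H_s)\le C|g|\big(X_s+\min(s,1)\big).
\end{equation}

We claim that $e_s(P)$ is a simple eigenvalue of $h_s(P)$, with a gap of at
least $s/4$. For $s\ge\frac12$ this follows by comparison with $g=0$, where the
gap is at least $3s/5$. Suppose that it holds for $s$. By \eqref{Xs}, the
restriction of $X_s$ to $\cF_{\ge s/2}$ has the simple eigenvalue $0$, with gap
$s/4$. By \eqref{pert} and the min-max principle, the claim holds for $s/2$.

\emph{Step 2: convexity.} Let $s$ be small, and suppose that $e_s$ is convex on
a ball $|P|\le R\le\frac25$. We show that
\begin{equation}\label{hess}
\operatorname{Hess}e_{s/2}-\operatorname{Hess}e_s=O(s^{1/3})\qquad
\text{on }|P|\le R-2\sqrt s .
\end{equation}
Let $|P|\le R-\sqrt s$. Put $u=\nabla e_s(P)$, $Y=h_s(P)-e_s(P)$ and
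$Y'=h_{s/2}(P)-e_{s/2}(P)$. Let $w$ and $w'$ be the velocities belonging to
$h_s$ and $h_{s/2}$. We have
$h_s(P+q)=h_s(P)+q\cdot w+q^2/2\ge e_s(P)+q\cdot u$. Taking $|q|=\sqrt s$ gives
\begin{equation}\label{kin}
\pm e\cdot(w-u)\le s^{-1/2}(Y+s).
\end{equation}

Let $H_f'$, $P_f'$ and $A'$ refer to the shell $s/2\le\om<s$, and put
$B=gA'-P_f'$. Then $w'=w+B$ and $h_{s/2}=h_s+w\cdot B+B^2/2+H_f'$. On the
spectral subspace $H_f'\le1$ we have $Y\ls X_s$, and on its complement
$1+v_s^2\ls X_s$. With \eqref{Xs}, \eqref{pert} and \eqref{kin} this gives
\begin{equation}\label{kin2}
\min(Y,1)+s\ls Y'+s,\qquad\pm e\cdot(w'-u)\ls s^{-1/2}(Y'+s).
\end{equation}
By Step 1, \eqref{kin}, \eqref{kin2} and analytic perturbation theory, the
functions $e_{s'}(P+q)-e_{s'}(P)-q\cdot u$, for $s'=s$ and $s'=s/2$, are
analytic and $O(s)$ for complex $|q|\le c\sqrt s$. Hence
\begin{equation}\label{cauchy}
|\partial^ke_s|+|\partial^ke_{s/2}|\ls s^{1-k/2},\qquad k=2,3,4 .
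\end{equation}

The operator $H_f'+u\cdot B$ has a coherent ground state $\Theta$, with energy
\[
F_s(u)=-g^2\int_{s/2}^s\kappa^2\,d\om\int_{S^2}\frac{|u_\perp|^2}{1-\nu\cdot u}\,d\nu .
\]
On $|u|\le\frac12$, all derivatives of $F_s$ are $O(g^2s)$. Also
$\|B\Theta\|\ls s$ and $\|B^2\Theta\|\ls s^2$. Let $\vp$ be the ground state of
$h_s(P)$, and put $\Psi=\vp\otimes\Theta$ and $\theta=e_s+F_s(u)-e_{s/2}$. By
\eqref{pert}, $|\theta|\le s/16$. We have
\[
Y'\Psi=\theta\Psi+\Psi',\qquad
\Psi'=(w-u)\vp\otimes B\Theta+\tfrac12\vp\otimes B^2\Theta .
\]
Here $\la\Psi,\Psi'\ra=O(s^2)$, since $\la\vp,w\vp\ra=u$. By \eqref{kin},
$\|(Y+s)^{-1/2}(w-u)\vp\|\ls1$. So \eqref{kin2} gives
$\|(Y'+s)^{-1/2}\Psi'\|\ls s$. Pair the equation with the component of $\Psi$
orthogonal to $\ker Y'$, and use the gap $s/8$. This gives
$\la\Psi,Y'\Psi\ra\ls s^2$. Pairing it with $\Psi$ then gives $\theta=O(s^2)$.

By \eqref{cauchy}, $\partial^3\theta=O(s^{-1/2})$. Second differences with step
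$s^{5/6}$ now yield $\partial^2\theta=O(s^{1/3})$. Since
$\partial^2F_s(\nabla e_s)=O(s^{1/2})$, this proves \eqref{hess}.

The constants above do not depend on $g$. Choose $s_0$ so small that, summed
over $s=2^{-j}s_0$, the errors in \eqref{hess} are at most $\frac14$ and the
losses of radius are at most $0.05$. For small $g$ we have
$\operatorname{Hess}e_{s_0}\ge\frac34$ on $|P|\le\frac25$. By induction,
$\frac12\le\operatorname{Hess}e_s\le1$ on $|P|\le0.35$ for all these $s$. Since
$e_s\to E$ by \eqref{pert}, the first claim of (a) follows. The other claims
follow from $E(0)\le Cg^2$ and
\[
H^0(P)\ge(1-C|g|)H_\infty(P)-C|g|,\qquad H_\infty(P)\ge\tfrac12\min(P^2,1).
\]
Part (b) follows from convexity in the same way as \eqref{kin}.

\emph{Step 3: proof of (c).} Let $s=80\sigma\le4$ and $\Pi=\one(X_s<s/4)$. Then
$X_s\Pi\le15H_f^{<s}$. This is clear where $H_f^{<s}\ge\frac1{15}$. Elsewhere
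$|P-P_f^{<s}|\le\frac25$, so on $\Ran\Pi$ the first factor is in its ground
state by Step 1, and $X_s\le\frac32H_f^{<s}$.

By \eqref{pert}, $X_s\le2X+C|g|\sigma$ and $X\le2X_s+C|g|\sigma$. Let $u$ be a
unit vector as in (c). Then $\la u,X_su\ra\le s/8$, so
$\frac12\le\la u,\Pi u\ra\le\sigma^{-1/2}\|X^{1/2}\Pi u\|$. Therefore
$\sigma/4\le30\la u,H_f^{<s}u\ra+C|g|\sigma$.
\end{proof}

We shall also use the following fact. If $K\in C_0^\infty(\RR^4)$, then
$K(H^0(P),P)$ is smooth in $P$, by the Helffer-Sj\"ostrand formula. So, in the
representation above, $K(H^0,P)$ is convolution in $x$ with an operator-valued
Schwartz function. In particular, if $F$ is smooth with bounded derivatives,
then $[K(H^0,P),F(x/t)]=O(1/t)$ as a map from $\cH$ to $D(H^0)$.

\section{Radiationless States}\label{s:rad}

In this section we determine the motion of the electron along a radiationless
sequence. We assume \eqref{V} and take $|g|$ small. We first locate the photons
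relative to the electron, by means of $r_x=r-\nu\cdot x$.

\begin{lemma}\label{near}
Let $\lambda<E_*$ and $\psi\in\Ran\one(H\le\lambda)$. For $\rho,\tau\ge0$,
\begin{equation}\label{enss}
\big\|\one(\pm r_x\ge\rho)\big(a_l\psi-\chi(H)e^{\pm i\tau(H+\om)}a_l\psi_{\pm\tau}\big)\big\|
\le C|g|\la2^{-l}\rho\ra^{-1}\|\psi\| .
\end{equation}
For $V=0$ and $\lambda=\Sigma+\frac1{10}$ we can take $\beta=\frac12$, and then
$C$ depends only on $\kappa$. Furthermore, for any numbers $\rho_l\ge0$,
\begin{equation}\label{far}
\limsup_{t\to\infty}\sum_l2^{-l}\|\one(|r_x|\ge\rho_l)a_l\psi_t\|^2
\ls\la\psi,H_f^+\psi\ra+\sum_l2^{-l}\la2^{-l}\rho_l\ra^{-2}\|\psi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{LC}, applied to half-spaces for fixed $r$ and $\nu$, gives
\begin{equation}\label{LC2}
\|\one(\pm r_x\ge\rho)\chi(H)e^{\pm is(H+\om)}\one(\pm r_x\le(1-\beta)(s+\rho))\|
\ls\la s+\rho\ra^{-m}
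\end{equation}
for $s,\rho\ge0$. From the form of $G_x$ we have
$\|\la2^{-l}r_x\ra^m\zeta_lJ\psi_s\|\ls|g|2^{-l}\|\psi\|$. Inserting these two
bounds in \eqref{pull} proves \eqref{enss} with $\chi(H)a_l\psi$ in place of
$a_l\psi$. For the remainder we use \eqref{high}. Since
$i[H+\om,r_x]=1-\nu\cdot v$, it gives
$\|\la2^{-l}r_x\ra(1-\chi(H))a_l\psi\|\ls|g|2^{-l}\|\psi\|$.

To prove \eqref{far}, apply \eqref{enss} to $\psi_t$. With the upper sign, let
$\tau\to\infty$. By \eqref{a+}, the second term has a weak limit. Its squared
norm is at most $\sum_j\|a_+(\zeta_lf_j)\psi_t\|^2$, where $(f_j)\subset\fh_c$
is an orthonormal basis of $\fh$. Summed over $l$ with the weights $2^{-l}$,
this is at most $2\la\psi,H_f^+\psi\ra$. With the lower sign, take $\tau=t$.
The second term is at most $\|\one(r_x\le0)\chi(H)e^{-it(H+\om)}a_l\psi\|$. This
tends to zero by \eqref{LC2}, and dominated convergence applies to the sum.
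\end{proof}

Let $(\psi^i)$ be a radiationless sequence of energy $\lambda_0<\lambda_*$. For
vectors or numbers depending on $i$ and $t\ge1$, we write $u\approx u'$ if
\[
\lim_{i\to\infty}\limsup_{T\to\infty}\frac1T\int_1^T\|u-u'\|^2dt=0 .
\]
We abbreviate $\psi=\psi^i_t$ and $\xi=x/t$. We also write $E(p)$ for the value
of $E$ on the sphere $|P|=p$.

\begin{proposition}\label{shell}
We have $\lambda_0\ge\Sigma$. If $p\in[0,0.33)$ is defined by
$E(p)=\lambda_0$, then $(H^0-\lambda_0)\psi\approx0$ and
$(|P|-p)\psi\approx0$.
\end{proposition}

\begin{proof}
By Theorem \ref{T1}, $\one(|x|\le R)\psi\approx0$ for every $R$. The potential
is infinitesimally bounded and tends to zero, so $V\psi\approx0$. Hence
$(H^0-\lambda_0)\psi\approx0$. Since $H^0\ge E(P)$, it remains to exclude
momenta with $E(P)<\lambda_0$. It suffices to show, for each
$\sigma\in(0,\frac1{40}]$, that
\[
u:=\one_S(P)\psi\approx0,\qquad
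S=\{|P|\le\tfrac13:\ 2\sigma\le\lambda_0-E(P)\le3\sigma\}.
\]

Put $u'=\one(|H^0-\lambda_0|\le\sigma)u$. Then $u'\approx u$ and
$e^{\mp i\tau H^0}u'\approx e^{\mp i\tau\lambda_0}u$, both in the graph norm of
$H^0$. By \eqref{enss} and \eqref{LC2} for $H^0$, with $\rho=0$,
\[
\|a_lu'\|\le C|g|\,\|u'\|
+\sum_\pm\|\one(|r_x|\ge\tau/2)a_le^{\mp i\tau H^0}u'\|+C_l\tau^{-1}.
\]
We use this for $l\le l_1$. Next, $a_l\one_S(P)=\one_S(P+\om\nu)a_l$, and
$P+\om\nu$ commutes with $r_x$. Hence, for all $\rho\ge0$,
\[
\|\one(|r_x|\ge\rho)a_lu\|\le\|\one(|r_x|\ge\rho)a_l\psi\| .
\]
We may therefore apply \eqref{far}, with $\rho_l=\tau/2$ for $l\le l_1$ and
$\rho_l=0$ for $l>l_1$.

The vector $u'$ lies in $\Ran\one(\sigma\le X\le4\sigma)$. By Proposition
\ref{free}(c),
\[
\frac\sigma{200}\|u'\|^2\le\la u',H_f^{<80\sigma}u'\ra
\le C\sum_{2^{-l}<160\sigma}2^{-l}\|a_lu'\|^2
\le C'g^2\sigma\|u'\|^2+\mathrm{Rem}.
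\]
The time average of Rem vanishes when we let $T\to\infty$, $i\to\infty$,
$\tau\to\infty$ and $l_1\to\infty$, in this order. The constant $C'$ depends
only on $\kappa$. So $u'\approx0$ if $|g|$ is small.
\end{proof}

Put $c=E'(p)/p$ if $p>0$, and $c=1$ if $p=0$. Then $\nabla E(P)=cP$ on the
sphere $|P|=p$, and $c\ge\frac12$.

\begin{proposition}\label{vir}
For every bounded continuous $F$, we have $F(\xi)\psi\approx F(cP)\psi$.
\end{proposition}

\begin{proof}
We may replace the $\psi^i$ by regular vectors in a fixed spectral subspace of
$H$, at distances from $\psi^i$ which tend to zero. The relations $\approx$
obtained so far persist.

Let $\Pi_\sigma=\one\big(|H^0-\lambda_0|\le\sigma,\ \big||P|-p\big|\le\sigma\big)$.
By Proposition \ref{free}(b), $\|\Pi_\sigma(v-cP)\Pi_\sigma\|\to0$ as
$\sigma\to0$. By Proposition \ref{shell}, $\Pi_\sigma\psi\approx\psi$ in the
graph norm. Also $\Pi_\sigma\xi\psi\approx\xi\psi$. Indeed, by \eqref{cone} we
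may replace $\xi$ by a smooth function of $\xi$ with compact support, and this
commutes with smooth cut-offs in $(H^0,P)$ up to $O(1/t)$. Therefore
\begin{equation}\label{vP}
\la P\psi,v\psi\ra\approx cp^2,\qquad
\la\xi\psi,v\psi\ra\approx c\la\xi\psi,P\psi\ra .
\end{equation}

Let $\tilde x$ be a smooth vector field which equals $x$ for large $|x|$ and
vanishes near the ball where $V$ may be singular. Then
\[
\partial_t\rRe\la\tilde x\psi,P\psi\ra\approx\rRe\la P\psi,v\psi\ra .
\]
This holds because $\nabla\tilde x-1$ and $\tilde x\cdot\nabla V$ vanish at
infinity, and because $\one(|x|\le R)\psi\approx0$ implies
$\one(|x|\le R)v\psi\approx0$. Integrating and using \eqref{vP}, we get
$\rRe\la\xi\psi,P\psi\ra\approx cp^2$.

Next, $\partial_t\|x\psi\|^2=2t\rRe\la\xi\psi,v\psi\ra$. Integrating and using
\eqref{vP} again, we get $\|\xi\psi\|^2\approx c^2p^2$. Hence
\[
\|(\xi-cP)\psi\|^2\approx c^2p^2-2c^2p^2+c^2p^2=0 .
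\]
Since $[\xi_a,P_b]=i\delta_{ab}/t$, it follows that
$e^{iq\cdot\xi}\psi\approx e^{icq\cdot P}\psi$ for each $q\in\RR^3$. This proves
the claim for Schwartz functions $F$. The general case follows by
approximation, since $\xi\psi$ and $P\psi$ are bounded.
\end{proof}

So far we have only statements about time averages. To obtain limits we use a
monotone observable, as in $N$-body scattering theory (see \cite{DGb}). Let
$p>0$, let $e$ be a unit vector, and let $\delta>0$ be small. Let
$K=K(H^0,P)$, where the function $K$ is real, smooth and supported within
$\delta$ of $(\lambda_0,pe)$. Let $\vartheta$ increase from $0$ to $1$ on the
interval $[cp/4,cp/2]$, with $\sqrt{\vartheta'}$ smooth. Put
\[
\Lambda(t)=K\vartheta(e\cdot\xi)K .
\]

\begin{lemma}\label{esc}
The strong limit $\Lambda^+=\lim e^{itH}\Lambda(t)e^{-itH}$ exists and commutes
with $H$. If $V=O(|x|^{-1-\mu})$, then $e^{itH^0}\Lambda(t)e^{-itH}$ and
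$e^{itH}\Lambda(t)e^{-itH^0}$ also converge strongly.
\end{lemma}

\begin{proof}
The kernel of $K$ decreases rapidly, and $|x|\ge cpt/4$ on the support of
$\vartheta$. So \eqref{V} gives $[V,\Lambda]=O(t^{-1-\mu})$. In the short-range
case, $V\Lambda=O(t^{-1-\mu})$ as well. With $f=\sqrt{\vartheta'}(e\cdot\xi)$,
\[
\partial_t\Lambda+i[H^0,\Lambda]=t^{-1}Kf\,(e\cdot v-e\cdot\xi)\,fK .
\]
Let $K'$ be a similar cut-off, supported within $2\delta$ of $(\lambda_0,pe)$,
with $K'K=K$. Then $fK=K'fK+O(1/t)$. By Proposition \ref{free}(b),
$K'(e\cdot v)K'\ge\frac34cpK'^2$ if $\delta$ is small. Also $e\cdot\xi\le cp/2$
on the support of $f$.

Thus, for both dynamics and up to integrable terms, the Heisenberg derivative
of $\Lambda$ is at least $\frac14cp\,t^{-1}Kf^2K$. Up to such terms it also has
the form $t^{-1}KfB_tfK$, with $B_t$ uniformly bounded. Since $\Lambda$ is
bounded, the first property gives
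$\int_1^\infty\|fKe^{-itH}u\|^2dt/t\ls\|u\|^2$, and likewise for $H^0$. The
second property and the Schwarz inequality then give the Cauchy criterion for
the three limits. Finally, $\Lambda(t+s)-\Lambda(t)\to0$ in norm, so
$\Lambda^+$ commutes with $H$.
\end{proof}

Choose finitely many pairs $(K_a,e_a)$ as above, with $\sum_aK_a^2=1$ near
$\{\lambda_0\}\times\{|P|=p\}$. By Proposition \ref{vir},
$\Lambda_a(t)\psi\approx K_a^2\psi$. Therefore
\begin{equation}\label{cover}
\Big\|\psi^i-\sum_a\Lambda_a^+\psi^i\Big\|\to0\qquad(i\to\infty).
\end{equation}

\begin{proposition}\label{cau}
Let $F\in C_0^\infty(\RR^3)$ and $F_t=e^{itH}F(x/t)e^{-itH}$. Then
\[
\lim_{i\to\infty}\ \limsup_{t,t'\to\infty}\|(F_t-F_{t'})\psi^i\|=0 .
\]
\end{proposition}

\begin{proof}
Put $\eta^i=\sum_aF(cpe_a)\Lambda_a^+\psi^i$ if $p>0$, and $\eta^i=F(0)\psi^i$
if $p=0$. By Propositions \ref{shell} and \ref{vir},
$\limsup_i\limsup_T\|F_t\psi^i-\eta^i\|_T\ls\delta$. Since
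$\|\partial_tF_t\psi^i\|\ls1/t$, a deviation of size $\eps$ at time $t$ persists
for a time of order $\eps t$. Hence
$\limsup_i\limsup_t\|F_t\psi^i-\eta^i\|\ls\delta^{2/3}$. Now let $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\emph{(a)} On $\Ran\Om_+$ we have $F_t\to F(0)$, by uniform localization. Let
$F\in C_0^\infty$ be real, and let $Y$ be a weak limit point of $F_t$ as
$t\to\infty$, compressed to $\cH_+$. It commutes with $H$, since $[H,F(x/t)]$
is $O(1/t)$ on $\cQ$. It commutes with $W_+(f)$, since $F(x/t)$ commutes with
$W(f_t)$.

Let $(\psi^i)$ be a radiationless sequence of energy below $\lambda_*$. Weak
limit points of $F_t\psi^i$ lie in the same spectral subspace of $H$ as
$\psi^i$, and hence in $\cH_+$. So Proposition \ref{cau} gives
\begin{equation}\label{Y}
\lim_{i\to\infty}\limsup_{t\to\infty}\|F_t\psi^i-Y\psi^i\|=0 .
\end{equation}
Apply Lemma \ref{red} to the difference of two limit points. It shows that $Y$
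is unique on $\cH_\ion\cap\Ran\one(H_e<\lambda_*)$. Let $Y_2$ be the limit point
of $F_t^2$ along the same sequence of times. Then $Y_2-Y^2\ge0$, and its
expectation in $\psi^i$ tends to zero by \eqref{Y}. By Lemma \ref{red},
$Y_2=Y^2$ on that subspace. Hence the convergence there is strong.

The limits form a $*$-representation of the continuous functions vanishing at
infinity. By \eqref{cone}, its spectral measure on $\Ran\one(H<\lambda_*)$ has
total mass one and is carried by $|u|<1$. This defines $u_+$ and proves (a).

\medskip
\emph{(b)} By Proposition \ref{shell}, there is no radiationless sequence of
energy below $\Sigma$. Lemma \ref{red} with $Y=1$ shows that $H_e\ge\Sigma$ on
$\cH_\ion$. Now let $F(u)=F_0(|u|)$ be radial. By \eqref{Y} and Propositions
\ref{shell} and \ref{vir}, $Y\psi^i-F_0(E'(p))\psi^i\to0$, where
$E(p)=\lambda_0$. Applying Lemma \ref{red} to $Y-F_0(E'(E^{-1}(H_e)))$, with
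$E'\circ E^{-1}$ extended continuously to $\RR$, we obtain
$|u_+|=E'(E^{-1}(H_e))$. By Proposition \ref{free}(a), $\nabla E$ is injective
on $|P|<\frac13$. So $P_+=(\nabla E)^{-1}(u_+)$ is well defined, and
$H_e=E(P_+)$. This is \eqref{Einstein}.

\medskip
\emph{(c)} Let $\psi$ be regular, with energy below $\lambda_*$. Write $x(t)$
and $v(t)$ for the Heisenberg operators. By \eqref{a+} and \eqref{pull},
\begin{gather*}
a_+(f^T)\psi=a(f^T)\psi
-ig\int_0^\infty b_T\big(\tau,x(\tau T)/T\big)\cdot v(\tau T)\psi\,d\tau,\\
b_T(\tau,z)=\iint\overline{f(\om,\nu)}\,\om^{1/2}\kappa(\om/T)
e^{i\om(\tau-\nu\cdot z)}\,d\om\,d\nu .
\end{gather*}
The first term tends to zero, because $\psi\in D(N^{1/2})$. The functions $b_T$
converge uniformly to $b_\infty$, and they decrease rapidly in $\tau$ for
$|z|\le\beta\tau$. By \eqref{cone}, the integrand is $O(\la\tau\ra^{-2})$,
uniformly in $T\ge1$.

Since $a_+(f^T)$ lowers the energy, it suffices to test with
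$\eta\in\Ran\one(H<\lambda_*)$. By (a),
$\bar b_T(\tau,x(\tau T)/T)\eta\to\bar b_\infty(\tau,\tau u_+)\eta$ in norm. By
(a) and \eqref{cone},
\[
\int_0^\tau v(\tau'T)\psi\,d\tau'=T^{-1}\big(x(\tau T)-x\big)\psi\to\tau u_+\psi .
\]
So the bounded functions $\tau\mapsto v(\tau T)\psi$ converge weakly to the
constant $u_+\psi$ on bounded intervals. The integral therefore converges weakly
to $\int_0^\infty b_\infty(\tau,\tau u_+)\cdot u_+\psi\,d\tau$. Carrying out the
$\tau$-integration gives \eqref{BN}.

Let $\eta\in\Ran\one(H<\lambda_*)$ be a vacuum, that is, let it be annihilated
by all $a_+(f)$. Then $f\mapsto a_+^*(f)\eta$ is a multiple of an isometry, so
$a_+^*(f^T)\eta\to0$ weakly. Pairing \eqref{BN} with $\eta$, for all $f$ and
$\psi$, and using $g\kappa(0)\ne0$, we find
\begin{equation}\label{vac}
u_+\eta=0 .
\end{equation}
The number of outgoing photons is the increasing limit, as $\sigma\to0$, of
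the number operators of the second factors in \eqref{split}. Suppose that it
took a finite value on a non-zero vector in the subspace $u_+\ne0$. The
annihilation operators commute with $u_+$, so by applying them we would obtain
a non-zero vacuum in that subspace. This contradicts \eqref{vac}.

\medskip
\emph{(d)} Let $\cM_0$ be the set of $\psi\in\Ran\one(H<E_*)$ for which
$\psi^0=\lim e^{itH^0}e^{-itH}\psi$ exists. Then $\psi^0\in\Ran\one(H^0<E_*)$.
Since $E_*\le\Sigma+\frac12$, the asymptotic Weyl operators of $H^0$ exist on
$\psi^0$. It follows that the limit exists on $W_+(f)\psi$ too. So it exists on
the closed span $\cM$ of all these vectors.

The projection onto $\cH_+\ominus\cM$ commutes with $H$ and $W_+(f)$. By Lemma
\ref{esc} and \eqref{cover}, it tends to zero on every radiationless sequence
with energy in $(\Sigma,\lambda_*)$. By Lemma \ref{red} and (b), $\cM$ contains
the subspace $u_+\ne0$. The same argument applies with $H$ and $H^0$
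interchanged. The two limits intertwine the energies and the asymptotic
velocities, and they are inverse to each other.\qed

\medskip
\noindent\emph{Proof of Corollary \ref{C}.} In \eqref{split}, $H$ is
absolutely continuous on the orthogonal complement of $\cK_\sigma\otimes\Om$.
Hence a vector $\eta$ in the singular continuous subspace below $\lambda_*$ is
a vacuum, and $H\eta=H_e\eta$. It is orthogonal to $\Ran\Om_+$, on which $H$ has
no singular continuous spectrum. By \eqref{vac} and \eqref{Einstein},
$H\eta=\Sigma\eta$. So $\eta=0$.

Let $V=-Z/|x|$ with $0<Z\le0.9$. By the diamagnetic inequality,
$H\ge H_f-Z^2/2$. Thus $\lambda_*\ge\frac1{20}$. Simultaneous dilations of the
electron and the photons preserve $D(H)$ and transform $H$ into
\[
\tfrac12e^{2\theta}(p+gA_\theta(x))^2+e^\theta(V+H_f),
\]
where $A_\theta$ has the cut-off $\kappa(e^\theta\om)$. This family is smooth in
$\theta$ as a map from $D(H)$ to $\cH$. With
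$\dot A=\partial_\theta A_\theta|_{\theta=0}$, its derivative at $\theta=0$ is
\[
H+\tfrac12v^2+g\rRe(v\cdot\dot A)\ \ge\ H-\tfrac12g^2\dot A^2\ \ge\
(1-Cg^2)H-Cg^2 .
\]
If $g_0$ is small, this is a strict Mourre estimate on every compact interval
in $(\frac1{40},\infty)$. By Mourre's theorem \cite{Mo}, the spectrum there is
absolutely continuous.\qed

\section{Supplement: Formulas on Fock Space}

For $f\in\fh$ and $u\in D(H_f^{1/2})$,
\begin{equation}\label{S1}
\|a(f)u\|\le\|\om^{-1/2}f\|\,\|H_f^{1/2}u\|,\qquad
\|a^*(f)u\|^2=\|a(f)u\|^2+\|f\|^2\|u\|^2 .
\end{equation}
The exponential vectors $\epsilon(f)=e^{a^*(f)}\Om$ span a dense subspace of
$\cF$. They satisfy
\begin{equation}\label{S2}
\la\epsilon(f),\epsilon(f')\ra=e^{\la f,f'\ra},\qquad
W(f)\epsilon(f')=e^{-\|f\|^2/2-\la f,f'\ra}\epsilon(f+f').
\end{equation}
The Fock space over $\fh\oplus\fh$ is identified with $\cF\otimes\cF$ through
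$\epsilon(f,f')=\epsilon(f)\otimes\epsilon(f')$. A contraction $j$ between
one-photon spaces defines a contraction $\Gamma(j)$ by
$\Gamma(j)\epsilon(f)=\epsilon(jf)$. One has $\Gamma(j)^*=\Gamma(j^*)$ and
\begin{equation}\label{S3}
a(f)\Gamma(j)=\Gamma(j)a(j^*f),\qquad\Gamma(j)a^*(f)=a^*(jf)\Gamma(j).
\end{equation}
If $j$ is an isometry, then so is $\Gamma(j)$, and
$\Gamma(j)\phi(f)=\phi(jf)\Gamma(j)$.

\begin{thebibliography}{99}\small
\bibitem{AG} W.~O. Amrein, V. Georgescu, On the characterization of bound states
and scattering states in quantum mechanics, Helv. Phys. Acta 46 (1973).
\bibitem{BFS} V. Bach, J. Fr\"ohlich, I.~M. Sigal, Spectral analysis for systems
of atoms and molecules coupled to the quantized radiation field, Comm. Math.
Phys. 207 (1999).
\bibitem{BFSS} V. Bach, J. Fr\"ohlich, I.~M. Sigal, A. Soffer, Positive
commutators and the spectrum of Pauli-Fierz Hamiltonian of atoms and molecules,
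Comm. Math. Phys. 207 (1999).
\bibitem{BKZ} V. Bach, F. Klopp, H. Zenk, Mathematical analysis of the
photoelectric effect, Adv. Theor. Math. Phys. 5 (2001).
\bibitem{BN} F. Bloch, A. Nordsieck, Note on the radiation field of the
electron, Phys. Rev. 52 (1937).
\bibitem{BF} J.-F. Bony, J. Faupin, Resolvent smoothness and local decay at low
energies for the standard model of non-relativistic QED, J. Funct. Anal. 262
(2012).
\bibitem{Ch} T. Chen, Infrared renormalization in non-relativistic QED and
scaling criticality, J. Funct. Anal. 254 (2008).
\bibitem{CFFS} T. Chen, J. Faupin, J. Fr\"ohlich, I.~M. Sigal, Local decay in
non-relativistic QED, Comm. Math. Phys. 309 (2012).
\bibitem{CFP} T. Chen, J. Fr\"ohlich, A. Pizzo, Infraparticle scattering states
in non-relativistic QED I, Comm. Math. Phys. 294 (2010).
\bibitem{CT} J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for
multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973).
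\bibitem{DGb} J. Derezi\'nski, C. G\'erard, \emph{Scattering Theory of Classical
and Quantum $N$-Particle Systems}, Springer, 1997.
\bibitem{DG} J. Derezi\'nski, C. G\'erard, Asymptotic completeness in quantum
field theory. Massive Pauli-Fierz Hamiltonians, Rev. Math. Phys. 11 (1999).
\bibitem{DGK} W. De Roeck, M. Griesemer, A. Kupiainen, Asymptotic completeness
for the massless spin-boson model, Adv. Math. 268 (2015).
\bibitem{DK} W. De Roeck, A. Kupiainen, Approach to ground state and
time-independent photon bound for massless spin-boson models, Ann. Henri
Poincar\'e 14 (2013).
\bibitem{En} V. Enss, Asymptotic completeness for quantum mechanical potential
scattering I, Comm. Math. Phys. 61 (1978).
\bibitem{FS} J. Faupin, I.~M. Sigal, On Rayleigh scattering in non-relativistic
quantum electrodynamics, Comm. Math. Phys. 328 (2014).
\bibitem{FGS1} J. Fr\"ohlich, M. Griesemer, B. Schlein, Asymptotic
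electromagnetic fields in models of quantum-mechanical matter interacting with
the quantized radiation field, Adv. Math. 164 (2001).
\bibitem{FGS2} J. Fr\"ohlich, M. Griesemer, B. Schlein, Asymptotic completeness
for Rayleigh scattering, Ann. Henri Poincar\'e 3 (2002).
\bibitem{FGS3} J. Fr\"ohlich, M. Griesemer, B. Schlein, Asymptotic completeness
for Compton scattering, Comm. Math. Phys. 252 (2004).
\bibitem{FGSi1} J. Fr\"ohlich, M. Griesemer, I.~M. Sigal, Spectral theory for
the standard model of non-relativistic QED, Comm. Math. Phys. 283 (2008).
\bibitem{FGSi2} J. Fr\"ohlich, M. Griesemer, I.~M. Sigal, Spectral
renormalization group and local decay in the standard model of the
non-relativistic quantum electrodynamics, Rev. Math. Phys. 23 (2011);
arXiv:0904.1014.
\bibitem{FMS} J. Fr\"ohlich, G. Morchio, F. Strocchi, Charged sectors and
scattering states in quantum electrodynamics, Ann. Phys. 119 (1979).
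\bibitem{FP} J. Fr\"ohlich, A. Pizzo, Renormalized electron mass in
nonrelativistic QED, Comm. Math. Phys. 294 (2010).
\bibitem{Ge} C. G\'erard, On the scattering theory of massless Nelson models,
Rev. Math. Phys. 14 (2002).
\bibitem{Gr} M. Griesemer, Exponential decay and ionization thresholds in
non-relativistic quantum electrodynamics, J. Funct. Anal. 210 (2004).
\bibitem{GK} M. Griesemer, On Rayleigh scattering in the massless Nelson model
(joint work with V. Ku{\ss}maul), conference talk, Paderborn, May 2026.
\bibitem{GZ} M. Griesemer, H. Zenk, On the atomic photoeffect in
non-relativistic QED, Comm. Math. Phys. 300 (2010).
\bibitem{HH} D. Hasler, I. Herbst, On the self-adjointness and domain of
Pauli-Fierz type Hamiltonians, Rev. Math. Phys. 20 (2008).
\bibitem{Hi} F. Hiroshima, Self-adjointness of the Pauli-Fierz Hamiltonian for
arbitrary values of coupling constants, Ann. Henri Poincar\'e 3 (2002).
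\bibitem{Mo} E. Mourre, Absence of singular continuous spectrum for certain
self-adjoint operators, Comm. Math. Phys. 78 (1981).
\bibitem{Pi} A. Pizzo, One-particle (improper) states in Nelson's massless
model, Ann. Henri Poincar\'e 4 (2003).
\bibitem{Ru} D. Ruelle, A remark on bound states in potential-scattering theory,
Nuovo Cimento A 61 (1969).
\bibitem{Si} I.~M. Sigal, Ground state and resonances in the standard model of
the non-relativistic QED, J. Stat. Phys. 134 (2009).
\end{thebibliography}
\end{document}
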